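\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hit}{\operatorname{Hit}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\orb}{\pi_1^{\operatorname{orb}}}
\newcommand{\M}{\mathcal{M}}
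\newcommand{\sO}{\mathscr{O}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Spectral curves]{Maximal real curves and the Hitchin components of triangle groups and 2-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a hyperbolic triangle orbifold, or any other sphere of negative Euler characteristic with a total of three cone points and boundary circles. We classify the $\PSL_n(\R)$-Hitchin representations of $E$, for all $n$, by real algebraic curves. The spectral curve $\det(I+xA+yAB)=0$ of such a representation has the largest possible number of real components, and the representation is equivalent to this curve together with a real line bundle of odd degree on every oval. The areas of all but one of the ovals can be prescribed freely. They are global action variables for the Atiyah-Bott-Goldman form, and the line bundle provides the angles. By gluing, we obtain on the Hitchin component of every closed oriented hyperbolic 2-orbifold a completely integrable system of trace polynomials with global action-angle coordinates.
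\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Let $\mathcal{O}$ be a compact oriented 2-orbifold with $\chi(\mathcal O)<0$ and let $\Hit_n(\mathcal{O})$ be its $\PSL_n(\R)$-Hitchin component. Our subject is an explicit description of this space, and of its symplectic form, in every rank.

The model is Wolpert's theorem \cite{wolpert} that Fenchel-Nielsen lengths and twists are action-angle coordinates on Teichm\"uller space. The Hitchin components \cite{hitchin} of a closed surface carry Goldman's symplectic form \cite{goldman1984}. Darboux coordinates for it were found by Kim \cite{kim} and Choi-Jung-Kim \cite{cjk} when $n=3$, and by Sun-Wienhard-Zhang \cite{swz} and Sun-Zhang \cite{sz} for all $n$. Choi and Jung \cite{cj} treated orbifolds when $n=3$. They cut the orbifold into elementary pieces, where the parametrization of Choi-Goldman \cite{cg} is available. As they point out, what blocks the way to $n>3$ is that no comparable coordinates are known on the elementary pieces.

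The hardest piece is the sphere with three cone points, whose fundamental group is a triangle group. It has no simple closed geodesic and no ideal triangulation, so the coordinates of Fock-Goncharov \cite{fg} and Bonahon-Dreyer \cite{bd} do not apply. The dimension of its Hitchin component was computed by Long-Thistlethwaite \cite{lt}. Alessandrini-Lee-Schaffhauser \cite{als} showed that the component is a cell, by a parametrization that passes through Hitchin's nonlinear equations. Explicit families of matrices have been found in low rank and used to construct thin groups \cite{lrt}. We know of no earlier algebraic description for general $n$.

For a pair of pants there is a further point of view. Kenyon-Ovenhouse \cite{kov} identified its character variety with a dimer integrable system in the sense of Goncharov-Kenyon \cite{gk}. By Kenyon-Okounkov \cite{ko}, dimers with positive weights correspond to Harnack curves with one marked point on each compact oval, and the areas of these ovals are coordinates on the space of Harnack curves with given boundary. This theory rests on positivity, and it produces curves that meet the coordinate lines in real points. At a cone point the eigenvalues are roots of unity, and they repeat once $n$ exceeds the order. We show that the picture nevertheless persists, with a compactness property taking the place of positive weights.

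\subsection{Statement of results}
An \emph{elementary orbifold} $E$ is an oriented sphere with three ends, each a cone point or a boundary circle, such that $\chi(E)<0$. The group $\Gamma=\orb(E)$ has generators $s_1,s_2,s_3$, one for each end, with $s_1s_2s_3=1$. Fix $n\ge2$ and a set $\mathscr B$ of loxodromic conjugacy classes, one for each boundary circle. Let $\Hit_n^{\mathscr B}(E)$ be the space of classes of Hitchin representations with these boundary holonomies. For a triangle group $\mathscr B$ is empty.

Lift $\rho(s_1)$ and $\rho(s_2)$ to $A,B\in\SL_n(\R)$, continuously in $\rho$. The \emph{spectral polynomial} of $\rho$ is
\[
P_\rho(x,y)=\det(I+xA+yAB).
\]
Its coefficients are polynomials in traces. The projective curve $P_\rho=0$ meets the three coordinate lines in a finite set $Z$ that does not depend on $\rho$. Each $p\in Z$ records an eigenvalue of $A$, $B$ or $AB$, and we let $m_p$ be the multiplicity of that eigenvalue. Blow up $\PP^2$ at $Z$ and delete the strict transforms of the three lines. The result is a surface $U$, defined over $\R$, on which
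\[
\Omega=\frac{\der x}{x}\wedge\frac{\der y}{y}
\]
is a holomorphic symplectic form.

Let $\mathcal P$ be the affine space of real polynomials of degree $n$ whose homogenizations agree with that of $P_\rho$ on the three lines and vanish to order $m_p$ at each $p\in Z$. Every $P\in\mathcal P$ defines a compact curve $C\subset U$ of arithmetic genus
\begin{equation}\label{genus}
g=\binom{n-1}{2}-\sum_{p\in Z}\binom{m_p}{2}=\frac12\dim\Hit_n^{\mathscr B}(E).
\end{equation}

\begin{definition}
The curve $C$ is \emph{maximal} if it is reduced and irreducible, its only singularities are solitary nodes (real nodes with conjugate branches), and $C(\R)$ has $g+1$ connected components. The components that are not nodes are called \emph{ovals}. Let $\widetilde C$ be the normalization and $\widetilde g$ its genus. An \emph{odd bundle} is a line bundle on $\widetilde C$, defined over $\R$, that has degree $\widetilde g-1$ and odd degree on every oval.
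\end{definition}

The odd bundles on a maximal curve form a real torus of dimension $\widetilde g$. Our main theorem is the following classification.

\begin{theorem}\label{spectralthm}
Let $E$ be an elementary orbifold. For every $[\rho]\in\Hit_n^{\mathscr B}(E)$, the curve $C$ defined by $P_\rho$ is maximal, and the cokernel sheaf of $I+xA+yAB$, twisted as in (\ref{resolution}), is the direct image of an odd bundle $L$. The curves that occur form one connected component $\mathcal H$ of the set of maximal curves in $\mathcal P$. The map $[\rho]\mapsto(C,L)$ is a bijection
\[
\Hit_n^{\mathscr B}(E)\longrightarrow\{(C,L)\,|\,C\in\mathcal H,\ L\text{ is an odd bundle on }\widetilde C\}.
\]
Its inverse is obtained as follows. If the entries of a row vector $\psi$ form a real basis of $H^0(\widetilde C,L(1))$, then $A$ and $B$ are the unique matrices with $\psi\,(I+xA+yAB)=0$ on $\widetilde C$.
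\end{theorem}

For a triangle group, $\mathcal H$ is the component containing the curve of the Fuchsian representation. The next theorem parametrizes $\mathcal H$ and expresses the Atiyah-Bott-Goldman form $\omega^E$ in terms of the spectral data.

\begin{theorem}\label{actionthm}
The components of $C(\R)$ can be labeled $O_0,\dots,O_g$, continuously in $C\in\mathcal H$, so that $O_0$ is always an oval and each other $O_j$ is a node or bounds a disk in $U(\R)$. Let $a_j$ be the $\Omega$-area of this disk, with $a_j=0$ for a node. Then
\[
(a_1,\dots,a_g):\mathcal H\to[0,\infty)^g
\]
is a homeomorphism, and there is a symplectomorphism
\[
(\zeta_1,\dots,\zeta_g):\big(\Hit_n^{\mathscr B}(E),\omega^E\big)\to\Big(\C^g,\ \tfrac{\sqrt{-1}}2\sum_j\der\zeta_j\wedge\der\overline{\zeta}_j\Big)
\]
with $\pi|\zeta_j|^2=a_j$. When $C$ is smooth, the angles $\theta_j=\arg(\zeta_j)/2\pi$ are given by
\[
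L\otimes\kappa^{-1}=\sum_{j=1}^g\theta_j\oint_{O_j}\quad\text{in }\ \Pic^0(C)=H^0(C,K_C)^*/H_1(C;\Z),
\]
for suitable orientations of the ovals and a theta characteristic $\kappa$ that depends continuously on $C$.
\end{theorem}

Thus each of these spaces contains exactly one point with a rational spectral curve. Also, the Hamiltonian flow of any coefficient of $P_\rho$ is quasi-periodic. This includes the trace of a figure eight curve, whose flow was shown to be periodic by Camacho-Cadena \cite{camacho} for $n=3$ and a pair of pants.

When $E$ is a pair of pants, Theorems \ref{spectralthm} and \ref{actionthm} are in substance a combination of \cite{fg,gk,ko,kov}. The new cases are those with cone points, and our proof treats all cases together. Its starting point is that Hitchin representations with a given spectral curve form a compact set. So a real deformation of the cokernel through semistable sheaves can never acquire a section. We show that such a deformation exists unless $C$ is maximal and $L$ is odd. A separate estimate shows that the areas control the coefficients of the curve.

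The general case follows by gluing. Let $\mathcal O$ be closed, and let $\xi_1,\dots,\xi_m$ be a pants decomposition of the complement of its cone points. Each piece is an elementary orbifold or a disk with two cone points of order two. Let $\mathfrak a$ be the space of traceless real diagonal matrices and $\mathfrak a^+$ the cone of those with strictly decreasing entries. Put $\mathfrak a_i=\{v\in\mathfrak a\,|\,v_k=-v_{n+1-k}\text{ for all }k\}$ if $\xi_i$ bounds a disk of the second kind, and $\mathfrak a_i=\mathfrak a$ otherwise. Let $\ell_i\in\mathfrak a_i^+:=\mathfrak a_i\cap\mathfrak a^+$ list the logarithms of the eigenvalues of $\rho(\xi_i)$.

\begin{theorem}\label{globalthm}
Let $\mathcal O$ be a closed oriented 2-orbifold with $\chi(\mathcal O)<0$. The coefficients of the spectral polynomials of its elementary pieces Poisson commute on $\Hit_n(\mathcal O)$. If $a_1,\dots,a_N$ are the areas attached to all these pieces, there is a diffeomorphism
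\[
(\ell,\tau,\zeta):\Hit_n(\mathcal O)\to\prod_{i=1}^m\mathfrak a_i^+\times\prod_{i=1}^m\mathfrak a_i\times\C^N
\]
such that $\pi|\zeta_j|^2=a_j$ and
\[
\omega^{\mathcal O}=\sum_{i=1}^m\Tr(\der\ell_i\wedge\der\tau_i)+\frac{\sqrt{-1}}2\sum_{j=1}^N\der\zeta_j\wedge\der\overline\zeta_j .
\]
The common level sets of the spectral polynomials are exactly those of the functions $\ell_i$ and $|\zeta_j|$.
\end{theorem}

In Theorem \ref{globalthm} the actions are explicit, while the origin of the twists and angles involves a choice that we do not specify.

\subsection{Organization of the paper}
Section \ref{orbifolds} collects facts on Hitchin representations and proves that the spectral polynomial is a proper map. Section \ref{curves} translates representations into sheaves on $U$. In section \ref{data} we determine the curves and sheaves that come from Hitchin representations. Section \ref{actionangle} studies the areas of the ovals and completes the proofs of Theorems \ref{spectralthm} and \ref{actionthm}. Theorem \ref{globalthm} is proved in section \ref{gluing}.

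\section{Orbifolds and their Hitchin components}\label{orbifolds}
The later sections use three properties of $\Hit_n^{\mathscr B}(E)$: its points are irreducible, it is contractible, and the spectral polynomial is proper on it. We establish them in sections \ref{hitchinsec} and \ref{propersec}. In section \ref{bracketsec} we write down the Poisson bracket.

\subsection{Hitchin representations}\label{hitchinsec}
An element of $\PGL_n(\R)$ is \emph{loxodromic} if it is conjugate to $\exp v$ for some $v\in\mathfrak a^+$. We call $v$ its \emph{Jordan projection}. Traces of elements of $\PSL_n(\R)$ are computed in $\SL_n(\R)$ and are defined up to sign.

Let $\mathcal O$ be compact and oriented, with $\chi(\mathcal O)<0$ and $b$ boundary circles. A \emph{Fuchsian} representation is the holonomy of a hyperbolic structure with geodesic boundary, followed by the irreducible representation $\PSL_2(\R)\to\PSL_n(\R)$. A representation is \emph{Hitchin} if it can be deformed to a conjugate of a Fuchsian one while its boundary holonomies stay loxodromic. We write $\Hit_n(\mathcal O)$ for the space of their $\PGL_n(\R)$-conjugacy classes. The orbifold $\mathcal O$ has a finite regular cover that is a surface, and Hitchin representations restrict to Hitchin representations of this cover.

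We rely on the following known results.

\begin{theorem}\label{facts}
Let $\Sigma$ be a compact oriented surface with $\chi(\Sigma)<0$, and let $\rho$ be a Hitchin representation of $\pi_1(\Sigma)$.
\begin{enumerate}
\item \textup{(\cite[\S9]{lm})} If $\partial\Sigma\neq\emptyset$, then $\rho$ extends to a Hitchin representation of the double of $\Sigma$.
\item \textup{(\cite{labourie})} If $\Sigma$ is closed, nontrivial elements have loxodromic image. Any $n$ distinct attracting lines of such elements span $\R^n$, and any $n$ distinct repelling hyperplanes intersect trivially.
\item \textup{(\cite{mz})} If $\Sigma$ is closed, there is a geodesic current $\mu_\rho$ such that $i(\mu_\rho,\gamma)$ is the logarithm of the ratio of the extreme eigenvalues of $\rho(\gamma)$, for all $\gamma\ne1$.
\item \textup{(\cite[\S9]{fg}, \cite[\S9]{lm})} If $\partial\Sigma\neq\emptyset$, the boundary Jordan projections are linear in the logarithms of the Fock-Goncharov coordinates. These logarithms identify $\Hit_n(\Sigma)$ with the open cone on which all boundary Jordan projections lie in $\mathfrak a^+$. Each function $|\Tr\rho(\gamma)|$ is a finite sum of exponentials of linear functions with positive coefficients.
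\end{enumerate}
Moreover, if $\mathcal O$ is a closed orbifold, then $\Hit_n(\mathcal O)$ is a cell \cite{als}.
\end{theorem}

\begin{lemma}\label{irreducible}
A Hitchin representation of $\orb(\mathcal O)$ is irreducible over $\C$ on every subgroup of finite index. It sends elements of infinite order to loxodromic elements.
\end{lemma}
\begin{proof}
Pass to a surface cover and double it if it has boundary. An invariant subspace either contains the attracting line of a given loxodromic element or lies in its repelling hyperplane. The line and the hyperplane have infinitely many translates, so the subspace is $\C^n$ or $0$ by Theorem \ref{facts}(2). An element of infinite order has a loxodromic power. Its eigenvalues are therefore real with distinct moduli, and their signs agree because they do so at a Fuchsian point.
\end{proof}

In particular centralizers in $\PGL_n(\R)$ are trivial. The usual deformation theory shows that $\Hit_n(\mathcal O)$ is a manifold and that the boundary Jordan projections define a submersion $\Hit_n(\mathcal O)\to(\mathfrak a^+)^b$. Its fibers are the spaces $\Hit_n^{\mathscr B}(\mathcal O)$.

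\subsection{A proper trace function}\label{propersec}
Let $E$ be elementary. Fix a finite regular cover $\Sigma\to E$ by a surface, with deck group $G$.

\begin{lemma}\label{gamma0}
There is an element $\gamma_0\in\Gamma$, of infinite order and not conjugate into a boundary subgroup, such that $|\Tr\rho(\gamma_0)|$ is bounded in terms of the coefficients of $P_\rho$.
\end{lemma}
\begin{proof}
Expanding $\log\det$ shows that the coefficients of $\Tr(xA+yAB)^k$ are polynomials in those of $P_\rho$. The matrices $A$ and $AB$ represent $s_1$ and $s_3^{-1}$. After a cyclic permutation of the homogeneous coordinates, the same holds for any pair $\{u,v\}=\{s_i,s_{i-1}^{-1}\}$. Thus $k=2$ bounds $\Tr\rho(uv)$. If $u^2=v^3=1$, we use $k=5$. The cyclic words with two letters $u$ and three letters $v$ are $u^2v^3=1$ and $uvuv^2=[u,v]$, so $\Tr\rho([u,v])$ is bounded.

Give $E$ the hyperbolic structure with cusps in place of its boundary circles. It suffices to find $\gamma_0$ that is hyperbolic in this structure. Put $t_i=\cos(\pi/r_i)$ for an end of order $r_i$, and $t_i=1$ for a cusp. If the orders $2$ and $3$ both occur, the commutator of these two generators has trace $4t^2-1$ in $\SL_2(\R)$, where $t>\cos(\pi/6)$ belongs to the third end. This exceeds $2$. Otherwise order the three numbers as $t\ge t'\ge t''$, and use the ends belonging to $t$ and $t'$. Then $uv$ has trace $4tt'+2t''$. If $t''=0$, then $t,t'\ge\cos(\pi/4)$, not both with equality. If $t''>0$, then $t,t',t''\ge1/2$, not all with equality. In both cases the trace exceeds $2$.
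\end{proof}

Let $\mathcal G$ be the finite $G$-invariant set of oriented closed geodesics in $\Sigma$ lying over $\gamma_0$, and set
\[
f(\rho)=\sum_{\gamma\in\mathcal G}|\Tr\rho(\gamma)|,\qquad[\rho]\in\Hit_n(\Sigma).
\]

\begin{lemma}\label{bounded}
On a subset of $\Hit_n(\Sigma)$ where $f$ is bounded, the eigenvalues of each element of $\pi_1(\Sigma)$ are bounded.
\end{lemma}
\begin{proof}
The curves in $\mathcal G$ fill $\Sigma$. If they did not, the boundary of the subsurface that they fill would give a nonempty $G$-invariant family of disjoint simple closed geodesics in the interior of $\Sigma$. Its image in $E$ would contain an essential nonperipheral simple closed curve or a segment joining two cone points of order two. Neither exists.

Hence every closed curve $\delta$ in $\Sigma$ is homotopic to an edge path in the graph $\bigcup\mathcal G$. If this path crosses each edge at most $k$ times, then $i(c,\delta)\le k\sum_{\gamma\in\mathcal G}i(c,\gamma)$ for all closed curves $c$ in $\Sigma$, or in its double if $\partial\Sigma\ne\emptyset$. By density and continuity \cite{bonahon}, the inequality holds for the current $\mu_\rho$ in place of $c$. The eigenvalues of $\rho(\gamma)$ have one sign and product one, so a bound on the trace bounds $i(\mu_\rho,\gamma)$.
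\end{proof}

Recall that a sequence of irreducible real representations along which every trace is bounded has a convergent subsequence after conjugation \cite{procesi,rs}. Hitchin representations with fixed boundary classes form a closed set. So $f$ is proper on each fiber of the boundary map of $\Hit_n(\Sigma)$.

\begin{proposition}\label{contractible}
Every $\Hit_n^{\mathscr B}(E)$ is nonempty and contractible, and $\Hit_n(E)\to(\mathfrak a^+)^b$ is a fiber bundle.
\end{proposition}
\begin{proof}
For $b=0$ this is the last statement of Theorem \ref{facts}. Let $b>0$. The boundary map of $\Hit_n(\Sigma)$ is linear and submersive, so it is onto and its fibers are affine spaces. The Hessian of a positive sum of exponentials degenerates only in directions along which the sum is constant. Since $f$ is proper on each fiber, it has exactly one critical point there, a nondegenerate minimum.

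Consider a $G$-invariant fiber. The minimum is fixed by $G$. For a $G$-invariant metric, the gradient of $f$ is tangent to the fixed set, so $f$ has no other critical point on that set. The fixed set is therefore diffeomorphic to a Euclidean space. Thus $\Hit_n(\Sigma)^G\to(\mathfrak a^+)^b$ is a surjective submersion with Euclidean fibers. Its total space is connected, and it is a fiber bundle by \cite[Corollary 31]{meigniez}. Because centralizers are trivial, each point of $\Hit_n(\Sigma)^G$ extends uniquely and continuously to a representation of $\Gamma$. Connectedness gives $\Hit_n(\Sigma)^G=\Hit_n(E)$.
\end{proof}

The choices of lifts $(A,B)$ form a covering space of $\Hit_n(E)$, which is now seen to be trivial. We choose one sheet. A different choice changes only the signs of $x$ and $y$.

\begin{notation}
We write $\M=\Hit_n^{\mathscr B}(E)$, $M_1=A$, $M_2=AB$ and $\mathbf P([\rho])=P_\rho$.
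\end{notation}

On $\M$ the matrices $M_1$, $M_2$ and $M_1^{-1}M_2$ lie in fixed diagonalizable conjugacy classes. The pairs that represent points of $\M$ are open and closed among all real pairs in these classes. The dimension of $\M$ is the sum of the dimensions of the three classes minus $2(n^2-1)$. This equals $n^2+2-\sum m_p^2$, which gives the second equality in (\ref{genus}) because $\sum m_p=3n$.

\begin{proposition}\label{proper}
The map $\mathbf P$ is proper on $\M$.
\end{proposition}
\begin{proof}
If $P_\rho$ is bounded, so are the eigenvalues of $\rho(\gamma_0)$, by Lemmas \ref{irreducible} and \ref{gamma0}. Hence $f$ is bounded. Every element of $\Gamma$ has a power in $\pi_1(\Sigma)$, so all traces are bounded by Lemma \ref{bounded}.
\end{proof}

\subsection{The Poisson bracket}\label{bracketsec}
We normalize $\omega^{\mathcal O}$ by the trace form, and define Hamiltonian vector fields by $\iota_{\mathbb X_f}\omega=-\der f$. By \cite[\S4.1]{cj}, $\Hit_n^{\mathscr B}(\mathcal O)$ is open in a symplectic leaf of the character variety of the surface obtained by deleting the cone points. So its Poisson bracket is Goldman's bracket \cite{goldman1986} on that surface.

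For $E$ this surface is a pair of pants. It retracts to a ribbon graph with two vertices and three edges, whose cyclic orders at the two vertices are opposite. We put the holonomies $I,M_1,M_2$ on the edges. For a conjugation invariant function $f$ write $\der f=\Tr(f_1\,\der M_1+f_2\,\der M_2)$. Up to an overall sign fixed by the orientation, the Fock-Rosly form \cite{fr} of Goldman's bracket is
\begin{equation}\label{bracket}
\{f,h\}=\tfrac12\Tr(M_1f_1M_2h_2-M_2f_2M_1h_1)-\tfrac12\Tr(f_1M_1h_2M_2-f_2M_2h_1M_1),
\end{equation}
with one term for each vertex. Hence $\pm\mathbb X_f$ is given by
\begin{equation}\label{field}
\dot M_1=\tfrac12(M_1f_2M_2-M_2f_2M_1),\qquad\dot M_2=\tfrac12(M_1f_1M_2-M_2f_1M_1).
\end{equation}
Note that transposing both matrices reverses the sign of (\ref{bracket}).

\section{Preliminaries on spectral curves}\label{curves}
In this section we adapt the classical correspondence between determinantal representations and sheaves to the surface $U$. The blow-up is what allows repeated eigenvalues.

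\subsection{Curves on the symplectic surface}
Let $\varpi:S\to\PP^2$ be the blow-up at $Z$ and $D$ the strict transform of the three lines, so that $K_S=-D$ and $U=S\setminus D$. Over a neighborhood of $p=(x_0,0)\in Z$, the surface $U$ has coordinates $(s,y)$ with
\begin{equation}\label{chart}
x=x_0+ys,\qquad\Omega=\frac{\der s\wedge\der y}{x}.
\end{equation}
A cyclic permutation of the homogeneous coordinates preserves $\Omega$ and gives similar charts for the other two lines. We will write out local arguments only in the chart (\ref{chart}).

The matrix $I+xM_1+yM_2$ has corank $m_p$ at $p$, so $P_\rho\in\mathcal P$. For any $P\in\mathcal P$, the restriction to the line through $p$ vanishes to order exactly $m_p$. The strict transform $C$ of $P=0$ is therefore disjoint from $D$ and has arithmetic genus $g$. Tangent vectors $\dot P$ to $\mathcal P$ are the real sections of $\sO_S(C-D)=K_S(C)$. Since $S$ is rational, the residue map
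\begin{equation}\label{residue}
\dot P\mapsto\omega_{\dot P}=\frac{\dot P\,\der x}{xy\,\partial P/\partial y}
\end{equation}
identifies $T_P\mathcal P\otimes\C$ with $H^0(C,K_C)$, where $K_C$ is the dualizing sheaf.

\subsection{Matrices and sheaves}
Fix $P\in\mathcal P$ with curve $C$. By a \emph{sheaf on $C$} we mean a coherent sheaf on $U$ that is pure of dimension one and has support cycle $C$. Such a sheaf is locally the cokernel of a square matrix whose determinant defines $C$. Suppose that $\chi(F)=0$. Then $F$ is \emph{semistable} if $\chi(F')\le0$ for all subsheaves $F'$, and \emph{stable} if the inequality is strict whenever $0\ne F'\ne F$. A nonzero map from a stable sheaf on $C$ to a semistable one is injective, and hence an isomorphism.

Call a pair $(M_1,M_2)$ of complex matrices \emph{admissible} if $\det(I+xM_1+yM_2)=P$ and $M_1$, $M_2$, $M_1^{-1}M_2$ are diagonalizable. Put $K=z_0I+z_1M_1+z_2M_2$.

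\begin{proposition}\label{dictionary}
The exact sequence
\begin{equation}\label{resolution}
0\to\sO_{\PP^2}(-2)^n\overset{K}{\longrightarrow}\sO_{\PP^2}(-1)^n\to\varpi_*F\to0
\end{equation}
defines a bijection between conjugacy classes of admissible pairs and isomorphism classes of sheaves $F$ on $C$ with $H^0(F)=H^1(F)=0$. It respects real structures, and the matrices vary algebraically in a flat family of such sheaves. If the pair is irreducible, then $F$ is stable.
\end{proposition}
\begin{proof}
A pure one-dimensional sheaf $\mathcal F$ on $\PP^2$ has no cohomology if and only if it is the cokernel of a square linear matrix as in (\ref{resolution}); see \cite[Proposition 1.11]{beauville}. The generators are $H^0(\mathcal F(1))$, and the relations are the kernel of
\begin{equation}\label{syzygy}
H^0(\mathcal F(1))\otimes H^0(\sO_{\PP^2}(1))\to H^0(\mathcal F(2)).
\end{equation}
This description is functorial and commutes with base change. Our curves avoid the three coordinate points, so the coefficient matrices are invertible and we can normalize the first one to be $I$.

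Near $p=(x_0,0)$, multiplication by $y$ is injective on $\mathcal F$, and $\mathcal F/y\mathcal F$ is the cokernel of $I+xM_1$. So $M_1$ has no nontrivial Jordan block at $p$ exactly when $(x-x_0)\mathcal F\subset y\mathcal F$. This says that $s=(x-x_0)/y$ acts on $\mathcal F$, that is, $\mathcal F=\varpi_*F$ for a sheaf $F$ on $U$. Morphisms commute with $s$ automatically, so $\varpi_*$ is fully faithful on these sheaves. This proves the bijection.

A subsheaf $F'\subset F$ has no sections, so $\chi(F')\le0$. If $\chi(F')=0$, then $\varpi_*F'$ has a linear resolution that injects into (\ref{resolution}). Its space of generators is invariant under $M_1$ and $M_2$. For an irreducible pair this forces $F'=0$ or $F'=F$.
\end{proof}

We call $F$ a \emph{Hitchin sheaf} if it corresponds to a point of $\M$. Hitchin sheaves are real and stable, and they have no sections.

\section{The spectral data of Hitchin representations}\label{data}
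This section contains the main argument. Lemma \ref{persist} turns Proposition \ref{proper} into a statement about families of sheaves. We apply it to modifications at a point in section \ref{singsec}, and to twists by line bundles in section \ref{ovalsec}. Throughout, $F$ is a Hitchin sheaf and $C$ is its curve.

\subsection{Real families}
\begin{lemma}\label{persist}
Let $(F_t)_{t\in T}$ be a flat family of sheaves on $C$ with $\chi=0$, defined over $\R$. Let $T'\subset T(\R)$ be a connected set on which $F_t$ is semistable. If $F_t$ is Hitchin for one $t\in T'$, then it is Hitchin for all $t\in T'$.
\end{lemma}
\begin{proof}
Having no cohomology is an open condition. So being Hitchin is open, by Proposition \ref{dictionary}. Suppose that $t_k\to t$ in $T'$ and that each $F_{t_k}$ is Hitchin. By Proposition \ref{proper}, we may conjugate and pass to a subsequence so that the corresponding pairs converge to a Hitchin pair, with sheaf $F_\infty$. Upper semicontinuity gives $\Hom(F_\infty,F_t)\ne0$. Since $F_\infty$ is stable and $F_t$ is semistable, they are isomorphic.
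\end{proof}

\subsection{Singular points}\label{singsec}
The modifications below are a sheaf version of Vinnikov's elementary transformations \cite{vinnikov}. For a sheaf $F'$ on $C$ and a point $w\in C$, let $k_w(F')$ be the minimal number of generators of $F'$ at $w$. A minimal square presentation shows that $\Ext^1(\C_w,F')$ has dimension $k_w(F')$. Each nonzero class gives an extension of $\C_w$ by $F'$ that is again pure.

\begin{lemma}\label{hecke}
Let $w\in C$ and let $F'\subset F$ be a subsheaf with quotient $\C_w$. If $w$ is real, assume that $F'$ is real. Then $k_w(F')=1$.
\end{lemma}
\begin{proof}
Suppose that $k_w(F')\ge2$. The nonsplit extensions $F_v$ of $\C_w$ by $F'$ form a flat family over the projective space $\PP\Ext^1(\C_w,F')$, and $F=F_{v_0}$ for some $v_0$. All of them are semistable. Indeed, a nonzero subsheaf of $F_v$ meets $F'$ in a subsheaf of colength at most one, and this intersection has $\chi\le-1$ because $F$ is stable.

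\emph{Case I: $w$ is real.} We have $H^0(F')=0$ and $\dim H^1(F')=1$. The connecting homomorphism defines a real linear map $\partial:\Ext^1(\C_w,F')\to H^1(F')$, and $F_v$ has a section exactly when $\partial v=0$. So some real $F_v$ has a section. Real projective space is connected, and this contradicts Lemma \ref{persist}.

\emph{Case II: $w$ is not real.} Choose a plane $V\subset\Ext^1(\C_w,F')$ containing $v_0$. Put $F''=F'\cap\overline{F'}$. Extending $F''$ by $v\in\PP V$ at $w$ and by $v'\in\PP\overline V$ at $\overline w$ gives a flat family $F_{v,v'}$ over $\PP^1\times\PP^1$. It is defined over $\R$, with real locus the sphere $v'=\overline v$. The non-semistable locus is Zariski closed \cite[Proposition 2.3.1]{hl}. By the first paragraph it misses the two rulings $v=v_0$ and $v'=\overline{v}_0$. So it is finite. By Lemma \ref{persist}, $F_{v,\overline v}$ is Hitchin for all but finitely many $v$.

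Now $H^1(F'')$ is a plane with a real structure. Let $\partial:V\to H^1(F'')$ be the connecting map. Then $F_{v,\overline u}$ has a section exactly when $\partial v\wedge\overline{\partial u}=0$. If $\partial$ were bijective, $\partial v$ would span a real line for a whole circle of points $v$, and $F_{v,\overline v}$ would have a section for all of them. So $\partial$ has a kernel, spanned by some $v_1$. As $\partial v_0\wedge\overline{\partial v_0}\ne0$, the sheaves $F_{v,v'}$ have no sections on the affine plane $\{v\ne v_1,\ v'\ne\overline v_1\}$.

The traces of all words in $M_1$ and $M_2$ are polynomials on this affine plane. They are bounded on its real locus by Proposition \ref{proper}, so they are constant. An irreducible representation is determined by its character. Hence $F_{v,\overline v_0}\cong F$ for all $v\ne v_1$. By semicontinuity there is a nonzero map from $F$ to the semistable sheaf $F_{v_1,\overline v_0}$. It must be an isomorphism, although the target has a section. This is a contradiction.
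\end{proof}

\begin{proposition}\label{nodes}
The curve $C$ is reduced and irreducible, and its singular points are solitary nodes. If $\nu:\widetilde C\to C$ is the normalization, then $F=\nu_*L$ for a real line bundle $L$ of degree $\widetilde g-1$.
\end{proposition}
\begin{proof}
Let $w\in C$ and $k=k_w(F)$. Work over $\R$ if $w$ is real and over $\C$ otherwise. In local coordinates $(u_1,u_2)$ at $w$, the sheaf $F$ is the cokernel of a $k\times k$ matrix
\[
N=u_1N_1+u_2N_2+(\text{higher order terms}).
\]
A nonzero row vector $\lambda$ defines a quotient $F\to\C_w$ with kernel $F'$. Choose generators $e_1,\dots,e_k$ for which $\lambda$ is the last coordinate. Then $F'$ is generated by $e_1,\dots,e_{k-1},u_1e_k,u_2e_k$. Modulo the maximal ideal, the relations among these come from the columns of $N$ and involve only the last two generators. Therefore
\[
k_w(F')=k+1-\dim\operatorname{span}(\lambda N_1,\lambda N_2).
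\]
By Lemma \ref{hecke} this equals $1$ for every $\lambda$, so $k\le2$. If $k=1$, then $N$ has a nonzero linear term and $C$ is smooth at $w$. If $k=2$, then $\lambda N_1$ and $\lambda N_2$ are independent for all $\lambda\ne0$. Equivalently, the quadratic form $\det(u_1N_1+u_2N_2)$ has no nontrivial zero. This is impossible over $\C$. So $w$ is real and the form is definite, which means that $w$ is a solitary node.

Thus $C$ is reduced and nodal, and $F$ is torsion free of rank one and not locally free at any node. Such a sheaf is the direct image of a line bundle on $\widetilde C$. Since $F$ is stable it is indecomposable, so $\widetilde C$ is connected. The degree follows from $\chi(F)=0$.
\end{proof}

\subsection{Ovals}\label{ovalsec}
The parity argument in the next proof is familiar from the theory of real solutions of the Kadomtsev-Petviashvili equation \cite{dn}. For the standard facts on real curves see \cite{gh}.

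\begin{proposition}\label{maximal}
The curve $C$ is maximal and $L$ is an odd bundle. The fiber of $\mathbf P$ over $C$ is homeomorphic, through $F=\nu_*L$, to the torus of all odd bundles.
\end{proposition}
\begin{proof}
Two effective real divisors on $\widetilde C$ with the same degree, and with the same parity on each oval, are joined by a path of such divisors. Indeed, two points on one oval can merge and leave it as a conjugate pair. Two real line bundles can be written as $\sO(D_1-D_0)$ and $\sO(D_2-D_0)$ with all $D_i$ real and effective. Also, $\nu_*L'$ is stable for every line bundle $L'$ of degree $\widetilde g-1$, since its nonzero subsheaves have finite colength. By Lemma \ref{persist}, $\nu_*L'$ is therefore Hitchin whenever $L'$ is real and has the same degree and parities as $L$.

Let $r$ be the number of ovals on which $L$ has odd degree. Then $r\equiv\widetilde g-1\pmod 2$. If $r\le\widetilde g-1$, one point on each of these ovals and some conjugate pairs make up an effective divisor with the same degree and parities as $L$. This would give a Hitchin sheaf with a section. Hence $r\ge\widetilde g+1$. By Harnack's inequality $\widetilde C$ has at most $\widetilde g+1$ ovals. So it has exactly that many, and $L$ is odd on all of them. Together with the $g-\widetilde g$ nodes, $C(\R)$ has $g+1$ components. The map from the compact torus of odd bundles to the fiber is a continuous bijection, by Proposition \ref{dictionary}.
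\end{proof}

Put $\mathcal H=\mathbf P(\M)$. We have proved the bijection in Theorem \ref{spectralthm}, and (\ref{syzygy}) gives the stated inverse. It remains to see that $\mathcal H$ is a connected component of the set of maximal curves. This is done in section \ref{toricsec}.

\section{Action-angle coordinates on elementary orbifolds}\label{actionangle}
We now bring in the symplectic form. In sections \ref{flowsec} and \ref{areasec} we show that the areas of the ovals generate a torus action. In section \ref{estimatesec} we prove that its moment map is proper, and in section \ref{toricsec} we identify the action with the standard one on $\C^g$.

\subsection{Linearization of the flows}\label{flowsec}
Let $\M^\circ\subset\M$ be the open set where $C$ is smooth.

\begin{lemma}\label{dense}
The set $\M^\circ$ is dense in $\M$.
\end{lemma}
\begin{proof}
Otherwise there is an open set on which $\mathbf P$ has constant rank and $C$ has a constant number $g-\widetilde g>0$ of nodes. The nodes move smoothly there, so every $\dot P$ in the image of $\der\mathbf P$ vanishes at them. Then $\omega_{\dot P}$ is holomorphic on $\widetilde C$, and the rank is at most $\widetilde g$. The fibers have dimension $\widetilde g$ by Proposition \ref{maximal}. This contradicts $\dim\M=2g$.
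\end{proof}

The next lemma says that our system behaves like those carried by moduli of sheaves on Poisson surfaces \cite{bottacin} and by dimers \cite{gk}. We verify it directly.

\begin{lemma}\label{linear}
Let $\varphi$ be a smooth function on an open subset of $\mathcal P$. The Hamiltonian flow of $\varphi\circ\mathbf P$ preserves $\mathbf P$. On $\M^\circ$ it translates $L$ with velocity
\[
\pm\der\varphi\in H^0(C,K_C)^*=T_0\Pic^0(C),
\]
where we use (\ref{residue}) and the sign is universal.
\end{lemma}
\begin{proof}
By Lemma \ref{dense} we may work on $\M^\circ$. The differentials of the functions $\varphi=\log|P(u,v)|$, for generic real $(u,v)$, span the cotangent space of $\mathcal P$. So it suffices to treat these. Write $K=I+xM_1+yM_2$ and
\[
R=K(u,v)^{-1},\qquad N=M_1RM_2-M_2RM_1,\qquad l=\tfrac12(vx+uy).
\]
Here $f_1=uR$ and $f_2=vR$, so (\ref{field}) gives $\dot K=lN$. From $K=R^{-1}+(x-u)M_1+(y-v)M_2$ we get
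\[
(x-u)N=KRM_2-M_2RK,\qquad(y-v)N=M_1RK-KRM_1 .
\]
The dual of $L(1)$ is the line bundle of row vectors $\psi$ on $C$ that is generically defined by $\psi K=0$. By the identities above, the equation $\dot\psi K+\psi\dot K=0$ has the two solutions
\[
\dot\psi_1=\frac{l}{x-u}\,\psi M_2R,\qquad\dot\psi_2=-\frac{l}{y-v}\,\psi M_1R .
\]
In particular the variation of $\det K$ vanishes on $C$. It also vanishes at the origin, so it is zero and the flow preserves $\mathbf P$.

The solution $\dot\psi_1$ is regular off the projective line $x=u$, and $\dot\psi_2$ is regular off the line $y=v$. These two open sets cover $C$, and
\[
\dot\psi_1-\dot\psi_2=-h\psi,\qquad h=\frac{l}{(x-u)(y-v)}.
\]
So the velocity of $L$ is, up to sign, the class of the cocycle $h$ in $H^1(C,\sO_C)$. Its pairing with $\omega_{\dot P}$ is the sum of the residues of $h\,\omega_{\dot P}$ along $x=u$, namely
\[
\sum_{P(u,y)=0}\operatorname{Res}\frac{(v+y)\,\dot P(u,y)\,\der y}{2y(y-v)P(u,y)}=-\frac{\dot P(u,v)}{P(u,v)}=-\der\varphi(\dot P).
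\]
Here we used the residue theorem on the $y$-line. There is no residue at $0$ or $\infty$, because $\dot P$ is $xy$ times a polynomial of degree at most $n-3$.
\end{proof}

\subsection{Areas of ovals}\label{areasec}
For a maximal curve, $C\setminus C(\R)$ consists of two conjugate halves. Each is a sphere with $g+1$ holes or punctures. As $C$ moves among maximal curves, an oval persists, and a node either persists or opens into a small oval. Since $\M$ is contractible, we can label the components $O_0,\dots,O_g$ and choose a half $C^+$ continuously on $\M$. These choices descend to $\mathcal H$, because $\mathbf P$ is proper with connected fibers. Orient the ovals as the boundary of $C^+$.

Put $X=\log|x|$, $Y=\log|y|$ and
\[
\alpha=X\,\der Y-Y\,\der X .
\]
This form is invariant under cyclic permutations of the homogeneous coordinates. On $U(\R)$, away from the exceptional curves, $\der\alpha=2\Omega$. In the chart (\ref{chart}) write $X=X_0+X_1$ with $X_0=\log|x_0|$. Then
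\[
\alpha=\der\big((X_0-X_1)Y\big)+2X_1\,\der Y,
\]
and the last term is smooth on $U(\R)$ because $X_1$ is divisible by $y$ there. Multiply $(X_0-X_1)Y$ by a cutoff function near each real $p\in Z$, and subtract the differentials from $\alpha$. This gives $2\beta$, where $\beta$ is a smooth primitive of $\Omega$ on all of $U(\R)$. We define
\begin{equation}\label{action}
I_j=\oint_{O_j}\beta=\frac12\,\mathrm{p.v.}\oint_{O_j}\alpha .
\end{equation}
The principal value is taken by deleting the sets $|y|<\epsilon$ in the charts (\ref{chart}). If $O_j$ is a node then $I_j=0$. If it bounds a disk then $|I_j|$ is the area of that disk.

\begin{lemma}\label{periods}
Near each point of $\mathcal H$, the function $I_j$ extends smoothly to $\mathcal P$, and
\[
\der I_j(\dot P)=\oint_{O_j}\omega_{\dot P}
\]
on $\mathcal H$, where the integral is taken over a loop in $C^+$ around $O_j$. The sum of the $I_j$ is constant, and any $g$ of them are local coordinates on $\mathcal P$. If $O_j$ is a node, it opens into an oval on one side of the hypersurface $I_j=0$ and disappears from the real curve on the other side.
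\end{lemma}
\begin{proof}
For an oval, smoothness is clear, and the formula computes the area swept out as the oval moves. Near a node, the Morse lemma with parameters puts the real curve in the form $u_1^2+u_2^2=\epsilon(P)$. Then $I_j$ is $\epsilon(P)$ times a smooth nonvanishing function. The formula holds at $\epsilon=0$ as well, where the period is a residue.

The $g+1$ loops bound in $C^+$, so $\sum\der I_j=0$. Suppose that $g$ of the periods of $\omega_{\dot P}$ vanish. Then all of them do. So $\omega_{\dot P}$ is holomorphic on $\widetilde C$ and has no periods on the ovals. Any $\widetilde g$ ovals form a system of $a$-cycles, and therefore $\dot P=0$. This proves the remaining claims.
\end{proof}

\begin{proposition}\label{torus}
Any $g$ of the functions $I_j$ form the moment map of a Hamiltonian action of $\mathbb T=\R^g/\Z^g$ on $\M$. The action preserves $\mathbf P$, and it is simply transitive on each fiber in $\M^\circ$.
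\end{proposition}
\begin{proof}
By Lemma \ref{linear} the flows commute and preserve the compact fibers of $\mathbf P$, so they are complete. On $\M^\circ$ the time $t$ flow of $I_j$ translates $L$ by $\pm t\oint_{O_j}$. Any $g$ ovals are part of a basis of $H_1(C;\Z)$. So the flows have period one and define a free action on each fiber in $\M^\circ$, which is a connected $g$-dimensional torus. By Lemma \ref{dense} they have period one everywhere.
\end{proof}

\subsection{Properness of the areas}\label{estimatesec}
For Harnack curves the ovals bound the holes of the amoeba, and one can argue by convexity \cite{ko}. We have no such description here, and we use Stokes' theorem on $C^+$ instead. The bound (\ref{mass}) is a crude form of the amoeba area bound of \cite{pr}.

\begin{proposition}\label{properarea}
The map $(I_0,\dots,I_g):\M\to\R^{g+1}$ is proper.
\end{proposition}
\begin{proof}
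By Proposition \ref{proper} and Lemma \ref{dense}, it suffices to rule out a sequence of smooth curves $C_k\in\mathcal H$ with bounded $I_j$ and unbounded polynomials $P_k$. We pass to subsequences freely.

\emph{Step 1: a disk on which $\alpha$ is large.} Write $P_k=1+\sum c_{ij}x^iy^j$ and define $t_k\to\infty$ by $e^{t_k}=\max|c_{ij}|^{1/(i+j)}$. The polynomials $P_k(e^{-t_k}x,e^{-t_k}y)$ converge to a nonconstant polynomial $Q$ with $Q(0,0)=1$. Substitute $y=xe^w$. Choose a disk $\Delta$ in the strip $0<\operatorname{Im}w<\pi$ on which $Q(x,xe^w)$ has a holomorphic root $x=q(w)$ of constant multiplicity. This root does not vanish. The discriminant of $P_k(x,xe^w)$ with respect to $x$ has a bounded number of zeros in the strip, so after shrinking $\Delta$ we may assume that it has none in $\Delta$.

Then $C_k$ contains the graph $x=e^{-t_k}q_k(w)$ of a holomorphic function on $\Delta$, with $q_k\to q$ locally uniformly. The graph has no real point, so it lies in one half of $C_k$. We call this half $C_k^+$, which at most changes the signs of the $I_j$, and we identify the graph with $\Delta$. With $W=\operatorname{Re}w$ we have, on compact subsets of $\Delta$,
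\[
\alpha=X\,\der W-W\,\der X=-t_k\,\der W+O(1).
\]
Fix a smooth real 1-form $\chi$ with compact support in $\Delta$ and $\int\der W\wedge\chi=1$. Then
\begin{equation}\label{large}
\int_{C_k^+}\alpha\wedge\chi=-t_k+O(1).
\end{equation}

\emph{Step 2: bounded potentials.} On the compact bordered surface $C_k^+\cup C_k(\R)$, solve the Neumann problem $\der{*}\der u_2=\der\chi$. The form $\chi-{*}\der u_2$ is closed and vanishes along the boundary. Since the surface is planar,
\[
\chi=\der u_1+{*}\der u_2
\]
with $u_1$ constant on each oval. The two summands are orthogonal in $L^2$, so their norms are at most $\|\chi\|$. On $\Delta$ the Laplacians of $u_1$ and $u_2$ are determined by $\chi$. Interior elliptic estimates bound the oscillations of $u_1$ and $u_2$, independently of $k$, on a smaller closed disk $\Delta'$ whose interior contains the support of $\chi$.

Outside $\Delta'$ the two functions are harmonic and conjugate up to sign. Along each oval, $u_2$ has zero normal derivative, while $u_1$ is constant with zero total flux. By the maximum principle and Hopf's lemma, both attain their extrema in $\Delta'$. After adding constants, $|u_1|$ and $|u_2|$ are bounded independently of $k$.

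\emph{Step 3: Stokes' theorem.} On $C_k$ we have
\[
{*}\alpha=\eta:=X\,\der\arg y-Y\,\der\arg x ,
\]
which is the regulator form of the pair $(x,y)$. Since $\Omega$ restricts to zero on $C_k$, the form $\eta$ is closed and $\der X\wedge\der Y=\der\arg x\wedge\der\arg y$. By B\'ezout's theorem, a fiber of $(\arg x,\arg y)$ on $C_k$ has at most $n^2$ isolated points. Hence
\begin{equation}\label{mass}
\int_{C_k}|\der\alpha|\le8\pi^2n^2 .
\end{equation}

Fix $k$ and delete from $C_k^+$ the sets $|y|<\epsilon$ in the charts (\ref{chart}). On the new boundary arcs, the integral of $|\alpha|$ is $O(\epsilon\log\epsilon)$. The integral of $|\eta|$ over the arcs near $p=(x_0,0)$ is at most $2\pi m_p\big|\log|x_0|\big|+o(1)$. On the ovals $\eta$ vanishes. Apply Stokes' theorem and let $\epsilon\to0$. Using (\ref{action}), we obtain
\begin{align*}
\Big|\int_{C_k^+}\alpha\wedge\der u_1\Big|&\le\sup|u_1|\,\Big(8\pi^2n^2+2\sum_j|I_j|\Big),\\
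\Big|\int_{C_k^+}\alpha\wedge{*}\der u_2\Big|&=\Big|\int_{C_k^+}\der u_2\wedge\eta\Big|\le c\,\sup|u_2|,
\end{align*}
where $c$ depends only on $n$ and $\mathscr B$. Both bounds are independent of $k$. This contradicts (\ref{large}).
\end{proof}

\subsection{The global chart}\label{toricsec}
The chart is obtained by spreading out a local Darboux chart with a Liouville flow. This is a standard device; compare Karshon-Ziltener \cite{kz}.

Let $\sigma$ be the involution $(M_1,M_2)\mapsto(M_1^T,M_2^T)$. It preserves $P$. Dualizing (\ref{resolution}) shows that it replaces $L$ by $K_{\widetilde C}\otimes L^{-1}$. The canonical bundle has even degree on each oval, so $\sigma$ preserves odd bundles and acts on $\M$. It reverses $\omega^E$ by (\ref{bracket}), and so it conjugates each element of $\mathbb T$ to its inverse.

\begin{proof}[Proof of Theorems \ref{actionthm} and \ref{spectralthm}]
As $\M$ is contractible, averaging gives a $\mathbb T$-invariant primitive $\lambda$ of $\omega^E$ with $\sigma^*\lambda=-\lambda$. Evaluating $\lambda$ on the generators of $\mathbb T$ gives a moment map $\mu$. It differs by a constant from the one in Proposition \ref{torus}, so it is proper by Proposition \ref{properarea}. The vector field $\mathbb Y$ defined by $\iota_{\mathbb Y}\omega^E=\lambda$ satisfies $\mathbb Y\mu=\mu$. It is therefore complete, and its flow $\phi_t$ retracts $\M$ by deformation onto each of the sets $\{|\mu|\le\epsilon\}$. Hence $\mu^{-1}(0)$ has the \v Cech cohomology of a point. By Lemma \ref{periods} and Proposition \ref{maximal}, $\mu^{-1}(0)$ is a finite union of fibers of $\mathbf P$, each a torus of dimension $\widetilde g$. So it is a single point $\rho_0$, and the curve of $\rho_0$ has $g$ nodes.

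Relabel so that these nodes are $O_1,\dots,O_g$. Put $a_j=\pm I_j$, with the sign for which $a_j\ge0$ near $\rho_0$. As $a_j(\rho_0)=0$, we have $\mu=(a_1,\dots,a_g)$ in the corresponding basis of $\Z^g$.

The group generated by $\mathbb T$ and $\sigma$ is compact and fixes $\rho_0$. Moser's argument gives an equivariant Darboux chart $\Phi_0$ from a ball in $\C^g$ onto a neighborhood of $\rho_0$. In this chart $\mathbb T$ acts diagonally and faithfully, and $\sigma$ is complex conjugation. Add to $\lambda$ the differential of a compactly supported function, invariant under $\mathbb T$ and odd under $\sigma$, so that it becomes the radial primitive near $\rho_0$. This does not change $\mu$. Now set
\[
\Phi(\zeta)=\phi_t\big(\Phi_0(e^{-t/2}\zeta)\big)\qquad(t\gg0).
\]
This is independent of $t$ and defines an equivariant symplectic embedding $\C^g\to\M$. It is onto, because every backward orbit of $\mathbb Y$ converges to $\rho_0$.

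In these coordinates $a_j=\pi\sum_kn_{jk}|\zeta_k|^2$, where $(n_{jk})\in\mathrm{GL}_g(\Z)$ has nonnegative entries. So $\mu(\M)$ is a simplicial cone inside $[0,\infty)^g$. The map $\mu$ is a submersion on $\M^\circ$, so boundary points of this cone come from nodal curves. Near $\rho_0$, a nodal curve has some $a_j=0$. Thus the boundary of the cone lies in the boundary of $[0,\infty)^g$, and the two cones coincide. Hence $(n_{jk})$ is a permutation matrix, and we may assume that $a_j=\pi|\zeta_j|^2$.

The fibers of $\mu$ are now single orbits. Since $\mathbf P$ is $\mathbb T$-invariant and $\mu$ factors through $\mathbf P$, the two maps have the same fibers. So $(a_1,\dots,a_g)$ is a homeomorphism from $\mathcal H$ onto $[0,\infty)^g$. Comparing the dimensions of the fibers shows that the number of nodes equals the number of vanishing $a_j$.

Suppose that $O_j$ is a node at some point. By Lemma \ref{periods}, $I_j$ vanishes and has a local extremum on $\M$ at that point. For $j=0$ this cannot happen: $I_0$ is a constant plus $\sum\pm a_j$, so its only critical point is $\rho_0$, where $O_0$ is an oval. Thus $O_0$ is always an oval, and for $j\ge1$ the component $O_j$ is a node exactly when $a_j=0$. Along a ray from the origin in $[0,\infty)^g$, an oval $O_j$ with $j\ge1$ is isotopic in $U(\R)$ to a small circle. So it bounds a disk, whose area is $a_j$.

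The points with all $\zeta_j$ real and positive are fixed by $\sigma$. They give a continuous family of theta characteristics $\kappa$ on the smooth curves in $\mathcal H$. The flow of $a_j$ adds $t$ to $\theta_j$ and translates $L$ by $\pm t\oint_{O_j}$. This gives the formula for the angles and proves Theorem \ref{actionthm}.

Finally, $\mathcal H$ is connected, and it is closed by Proposition \ref{proper}. Near any of its points, the $a_j$ extend to coordinates on $\mathcal P$. By Lemma \ref{periods}, a nearby curve is maximal only if $a_j\ge0$ for all $j$, and all such curves belong to $\mathcal H$. So $\mathcal H$ is open among maximal curves, and Theorem \ref{spectralthm} follows.
\end{proof}

\begin{remark}
As an illustration, take $n=3$ and the triangle group with orders $(3,3,4)$. Then $g=1$ and
\[
P_\rho=1+x^3+y+y^2+y^3-\tau xy,\qquad\tau=\Tr(A^2B).
\]
A singular point satisfies $3x^2=\tau y$ and $(1-y)(3y^2+4y+3)=0$. The only real one is $(\sqrt[3]{2},1)$, for $\tau=3\sqrt[3]{4}$. The Fuchsian value $\tau=2+2\sqrt2$ is slightly larger. Hence $\mathcal H$ is the half-line $\tau\ge3\sqrt[3]{4}$, and $3\sqrt[3]{4}$ is the minimum of $\Tr(A^2B)$ on this Hitchin component. In particular the center $\rho_0$ need not be Fuchsian.
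\end{remark}

\section{Global action-angle coordinates}\label{gluing}
In this section we assemble the elementary pieces. The decomposition follows that of Choi-Jung \cite{cj}, with disks containing two cone points of order two in the role of their full 1-suborbifolds. We keep the notation of Theorem \ref{globalthm}, and put $\mathfrak A=\prod\mathfrak a_i$ and $\mathfrak A^+=\prod\mathfrak a_i^+$. If $\mathcal O$ is a triangle orbifold, the theorem is contained in Lemma \ref{linear} and Theorem \ref{actionthm}.

\subsection{Varying the boundary}
\begin{lemma}\label{smoothareas}
For an elementary orbifold $E$, the areas $a_1,\dots,a_g$ can be labeled so that they are smooth on all of $\Hit_n(E)$.
\end{lemma}
\begin{proof}
The space $\Hit_n(E)$ is contractible by Proposition \ref{contractible}. So the real components and the half $C^+$ can be chosen continuously on it. The surface $U$ and the form $\beta$ depend smoothly on $\mathscr B$, and the proof of Lemma \ref{periods} shows that the $I_j$ are smooth. The isolated fixed point $\rho_0$ of the fiberwise torus action moves continuously with $\mathscr B$. Hence the label of its one oval, and the signs in $a_j=\pm I_j$, are constant.
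\end{proof}

Let $\mathcal Q$ be the space of tuples consisting of a point $\ell\in\mathfrak A^+$ and, for each elementary piece, a Hitchin class whose boundary holonomies are those prescribed by $\ell$. By Proposition \ref{contractible}, $\mathcal Q$ is a fiber bundle over $\mathfrak A^+$ with contractible fibers, so it is contractible. Restriction defines a map $r:\Hit_n(\mathcal O)\to\mathcal Q$.

\begin{lemma}\label{twists}
The Hamiltonian flows of the components of $\ell$ make $r$ a principal $\mathfrak A$-bundle.
\end{lemma}
\begin{proof}
Let $\widetilde{\mathcal Q}$ be the space of all classes of representations of $\orb(\mathcal O)$ that restrict to points of $\mathcal Q$. The elementary pieces have trivial centralizers. So by van Kampen's theorem, $\widetilde{\mathcal Q}\to\mathcal Q$ is a principal bundle for a product of groups $T_i$, one for each $\xi_i$.

If $\xi_i$ has elementary pieces on both sides, $T_i$ is the diagonal subgroup of $\PGL_n(\R)$, which centralizes $\rho(\xi_i)$. If $\xi_i$ bounds a disk with two cone points of order two, an extension over this disk is an involution conjugating $\rho(\xi_i)$ to its inverse. Such involutions exist because $\ell_i\in\mathfrak a_i$, and they are antidiagonal. They form a principal homogeneous space for the group $T_i$ of diagonal elements that are inverted by reversing the order of the entries. In both cases the identity component of $T_i$ is $\exp\mathfrak a_i$.

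The space $\Hit_n(\mathcal O)$ is a connected component of $\widetilde{\mathcal Q}$. As $\mathcal Q$ is simply connected, it is a principal bundle for the identity component $\exp\mathfrak A$. By Goldman \cite{goldman1986}, for $v\in\mathfrak a_i$ the function $\Tr(v\ell_i)$ generates, up to sign, the twist by $\exp(tv)$ along $\xi_i$. In the second case this multiplies the involution by $\exp(2tv)$. So these flows give the principal action, after rescaling some factors.
\end{proof}

\subsection{Existence of the coordinates}
\begin{proof}[Proof of Theorem \ref{globalthm}]
Goldman's bracket is a sum over intersection points. So restriction to each piece is a Poisson map, and functions from different pieces commute. By Lemma \ref{linear}, the coefficients of all the spectral polynomials commute. Likewise the areas $a_j$, which are smooth by Lemma \ref{smoothareas}, commute with each other and with $\ell$.

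The flow of $a_j$ commutes with $\mathfrak A$ and covers a circle action on $\mathcal Q$, so it is complete. We claim that it has period one. Its time one map is the twist by a smooth function $v:\mathcal Q\to\mathfrak A$. This twist changes $\omega^{\mathcal O}$ by $\pm\sum\Tr(\der v_i\wedge\der\ell_i)$, and the change must vanish. Hence $v$ is constant on the fibers of $\mathcal Q\to\mathfrak A^+$. Each fiber contains a point with $a_j=0$. The points above it are global minima of $a_j$, so the flow fixes them and $v=0$.

We thus have a Hamiltonian action of $\mathfrak A\times\R^N/\Z^N$ with moment map $(\ell,a)$. By Theorem \ref{actionthm} and Lemma \ref{twists}, this group has half the dimension of $\Hit_n(\mathcal O)$. The moment map is onto $\mathfrak A^+\times[0,\infty)^N$, and its fibers are single orbits. The stabilizer of a point is the product of the circles with $a_j=0$.

Choose a lattice $\Lambda\subset\mathfrak A$. Then $\Hit_n(\mathcal O)/\Lambda$ is a symplectic toric manifold. By the local normal form for torus actions, its moment map identifies the orbit space with the convex set $\mathfrak A^+\times[0,\infty)^N$. Karshon and Lerman \cite[Theorem 1.3]{kl} classify symplectic toric manifolds with a given orbit space and orbital moment map by the second cohomology of the orbit space, which vanishes here. So $\Hit_n(\mathcal O)/\Lambda$ is isomorphic, together with its moment map, to the standard model $\mathfrak A^+\times\mathfrak A/\Lambda\times\C^N$. Lifting to universal covers gives the coordinates $(\ell,\tau,\zeta)$.

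Every $\xi_i$ bounds an elementary piece, so the spectral polynomials determine $\ell$. For fixed $\ell$, they determine and are determined by the areas, by Theorem \ref{actionthm}. This gives the last assertion.
\end{proof}

\end{document}
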